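\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{defn}[1][Definition.]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}

\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}
\newcommand{\lan}{\langle}\newcommand{\ran}{\rangle}
\DeclareMathOperator{\Jac}{Jac}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Complete subvarieties of moduli space]{Complete subvarieties of moduli space via fiberwise branched covers and arithmetic}
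\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the moduli space $\cM_g$ of smooth complex curves contains a complete surface for every $g\ge6$, and a complete subvariety of dimension $d$ for every $g\ge3\cdot2^{d-1}$. Over $\C$ the previous bounds were $g\ge8$ and $g\ge2^{d+1}$. The smaller bounds were known only in positive characteristic.

Our families are towers of fiberwise branched covers. At the bottom is a complete family of genus-$3$ curves that are primitive degree-$t$ covers of a fixed elliptic curve. We (i) obtain such a family for every $t\ge5$ from a cocompact arithmetic subgroup of $\Sp_6(\Z)$, (ii) use the index formula for Hodge eigenbundles to show that there is none for $t\le4$, and that each step of the tower adds a dimension, and (iii) deduce that for every $n\ge1$ the largest complete subvarieties of $\cM_{3,n}$ are surfaces.
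\end{abstract}

\maketitle

\section{Introduction}

We use arithmetic groups, together with the index formula for fiberwise branched covers, to find complete subvarieties of the moduli space of curves in lower genus than before.

Write $\cM_g$ for the moduli space of smooth complex curves of genus $g\ge2$, and $r(g)$ for the largest dimension of a complete subvariety of $\cM_g$. Determining $r(g)$ is a long-standing problem; see \cite[Ch.\ 2]{hm}. Diaz \cite{diaz} proved that $r(g)\le g-2$, and hyperplane sections of the Satake compactification show that $r(g)\ge1$ for $g\ge3$. The known examples of higher dimension descend from the branched covering construction of Kodaira and Atiyah \cite{kodaira,atiyah}.

\smallskip
{\it Basic example.} The following form of that construction is due to Gonz\'alez-D\'iez and Harvey \cite{gh}. Let $u:C\to E$ be a nonconstant map from a curve of genus $2$ to an elliptic curve, and fix a nonzero point $e\in E$. The curve
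\[\{(p,q)\in C\times C: u(q)=u(p)+e\}\]
is complete and misses the diagonal. The double covers of $C$ branched at $p$ and $q$ therefore trace out a complete curve in $\cM_4$. These covers again map to $E$, so the step can be repeated. Each repetition adds one dimension and doubles the genus. This gives a complete surface in $\cM_8$, and in general
\begin{equation}\label{eqn:old}r(g)\ge d\quad\text{for }g\ge2^{d+1}.\end{equation}
See also \cite{zaal-thesis}. To our knowledge (\ref{eqn:old}) is the best bound previously known over $\C$.

More is known in characteristic $p>2$. There Zaal \cite{zaal} found a complete surface in $\cM_6$, and Choi \cite{choi} found complete subvarieties of dimension $d$ for $g\ge3\cdot2^{d-1}$. Their arguments depend on positive characteristic, and they leave open whether $\cM_6$ contains a complete surface over $\C$.

\smallskip
{\it A more general setting.} Since $\cM_3$ already contains complete curves, one would like to start the tower in genus $3$. For this the fibers should map to an elliptic curve. The fibers of a general complete family do not, and the obvious candidates, bielliptic curves, cannot move in a complete family.

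A related setting is studied by Tshishiku \cite{tshishiku}. A fiberwise branched cover splits the homology of the fiber into pieces, so its monodromy lies in a smaller arithmetic group. An index formula then computes the Chern classes of the pieces of the Hodge bundle from the normal bundles of the branch sections. In our construction we choose the arithmetic group, and the Torelli map supplies the branched covers. The index formula tells us which degrees are impossible, and it shows that our families have the expected dimension in moduli.

\smallskip
{\bf Standing assumption.} We work over $\C$, and varieties are reduced and irreducible.

\begin{defn}
Let $E$ be an elliptic curve. A \emph{$(g,E)$-family} is a smooth projective morphism $f:X\to B$ with connected fibers $X_b$ of genus $g\ge2$, together with a morphism $u:X\to E$ that is nonconstant on every fiber. The family is \emph{complete of dimension $d$} if $B$ is a projective variety of dimension $d$ and the moduli map $B\to\cM_g$ is finite. It is \emph{primitive of degree $t$} if each map $X_b\to E$ has degree $t$ and is surjective on $H_1(-;\Z)$.
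\end{defn}

Our first theorem settles the situation in genus $3$.

\begin{thm}[{\bf Genus three}]\label{thm:three}
Let $t\ge1$. There is an elliptic curve $E$ and a complete $(3,E)$-family of dimension $1$ that is primitive of degree $t$ if and only if $t\ge5$.
\end{thm}

Starting the tower from one of these families gives the main result.

\begin{thm}\label{thm:main}
Let $d\ge1$ and $g\ge3\cdot2^{d-1}$. Then there is a complete $(g,E)$-family of dimension $d$ for some elliptic curve $E$. In particular $r(g)\ge d$.
\end{thm}

This improves (\ref{eqn:old}) for every $d\ge2$, and it matches Choi's bound in positive characteristic. The first new case is the following.

\begin{cor}\label{cor:six}
The complex moduli spaces $\cM_6$ and $\cM_7$ contain complete surfaces.
\end{cor}

{\it Remark.} Our lower bound for $r(g)$ is still logarithmic in $g$. We do not decide whether $\cM_4$ or $\cM_5$ contains a complete surface.

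\subsection{Applications.} Section \ref{sec:app} contains two further results.

\smallskip
{\bf Pointed curves.} Let $\cM_{g,n}$ be the moduli space of smooth curves with $n$ distinct marked points. Choi \cite{choi} constructed complete surfaces in $\cM_{g,n}$ for all $g\ge3$ and $n\ge1$ in positive characteristic. His surfaces pass through a general point. Ours do not, but they exist over $\C$.

\begin{cor}\label{cor:pointed}
Let $n,d\ge1$ and $g\ge3\cdot2^{d-1}$. Then $\cM_{g,n}$ contains a complete subvariety of dimension $d+1$. The largest dimension of a complete subvariety of $\cM_{3,n}$ is exactly $2$.
\end{cor}

{\bf Covers of small degree.} The ``only if'' half of Theorem \ref{thm:three} explains why the bottom of the tower cannot be built from double covers. We prove it by comparing the degree of a Hodge eigenbundle with the number of poles of a $j$-invariant. It can also be deduced from the paramodular forms of Gritsenko--Nikulin \cite{gn}.

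\smallskip
{\bf Remark on proofs.} The new ingredient is the family in Theorem \ref{thm:three}. We obtain it by gluing a fixed elliptic curve to a family of $(1,t)$-polarized abelian surfaces; the gluing itself is standard \cite[\S12.1]{bl}. The difficulty is to avoid polarized products, which are not Jacobians of smooth curves. The closest earlier work is that of Flapan \cite{flapan1,flapan2}, who studies complete curves in Shimura subvarieties of $\cA_3$ and complete families of indecomposable non-simple abelian varieties, by means of codimension estimates and hyperplane sections. We do not use those results. Products form a divisor in the moduli space of $(1,t)$-polarized surfaces, and we avoid this divisor by an inequality for traces of totally positive numbers. The way we pass from one level of the tower to the next is that of \cite{gh}. The index formula is not new.

\subsection{Outline of paper.} Section \ref{sec:moduli} recalls facts about the Torelli map and constructs disjoint sections and double covers. Section \ref{sec:index} gives the index formula in the form we need. In Section \ref{sec:construct} we construct the genus-$3$ families and prove Theorem \ref{thm:main}. In Section \ref{sec:app} we prove Corollary \ref{cor:pointed} and finish the proof of Theorem \ref{thm:three}.

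\section{Moduli spaces, sections, and double covers}\label{sec:moduli}

This section collects the operations on families that we use later. Each of them requires a finite base change.

\subsection{Jacobians in genus two and three.}
We use the following classical facts; see \cite{ou} and \cite[Ch.\ 11]{bl}. For $g=2,3$, every principally polarized abelian variety of dimension $g$ is the Jacobian of a stable curve of compact type. The curve is smooth if and only if its Jacobian is \emph{indecomposable}, that is, not a product of principally polarized abelian varieties of smaller dimension. The Torelli map from the moduli space of curves of compact type to $\cA_g$ is proper.

\begin{prop}\label{prop:torelli}
Let $P\to\Sigma$ be a principally polarized abelian scheme of relative dimension $g\in\{2,3\}$ over a smooth projective curve. There is a finite surjective map $B\to\Sigma$ from a smooth projective curve, and a family $X\to B$ of stable curves of compact type with a section, such that $\Jac(X/B)\simeq P\times_\Sigma B$ as polarized abelian schemes.
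\end{prop}

\begin{proof}
After a finite \'etale base change, $P$ has a level-$3$ structure and is classified by a map to the fine moduli space $\cA_g[3]$. Curves of compact type with level-$3$ structure also have a fine moduli space, and its Torelli map to $\cA_g[3]$ is proper and surjective. The fiber product of this map with $\Sigma$ is thus proper and surjective over $\Sigma$. Normalizing a curve in it that dominates $\Sigma$ gives a family with the required Jacobian. To obtain a section, change base to the normalization of a curve in the total space that dominates the base.
\end{proof}

For a family $f:X\to B$ of stable curves over a smooth projective curve, and a section $p$ that avoids the nodes, set
\[\lambda(X)=\deg f_*\omega_{X/B}\qquad\text{and}\qquad\psi(p)=\deg p^*\omega_{X/B}.\]
We need two standard positivity statements, valid when $f$ is smooth of genus at least $2$.
\begin{enumerate}[(P1)]
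\item $\lambda(X)\ge0$, with equality if and only if all fibers are isomorphic. This follows from the Torelli theorem and the ampleness of the Hodge line bundle on $\cA_g$.
\item $\psi(p)\ge0$ for every section $p$ \cite{arakelov}.
\end{enumerate}

\subsection{Disjoint sections and branched covers.}
The next proposition is the translation trick from the basic example, carried out in families.

\begin{prop}\label{prop:sections}
Let $f:X\to B$ be a $(g,E)$-family over a projective variety, and let $n\ge1$. There is a projective variety $B_1$ with a finite surjective map $p_1:B_1\to X$ such that $X\times_BB_1\to B_1$ has $n$ disjoint sections $p_1,\dots,p_n$, the first of which is the given map.
\end{prop}

\begin{proof}
Choose distinct points $e_1=0,e_2,\dots,e_n$ of $E$, and consider
\[Z=\{(x_1,\dots,x_n)\in X\times_B\cdots\times_BX: u(x_i)=u(x_1)+e_i\text{ for all }i\}.\]
Each map $X_b\to E$ is finite and surjective, so the first projection $Z\to X$ is finite and surjective. Since $X$ is irreducible, some component $B_1$ of $Z$ surjects onto $X$. The coordinates give $n$ sections over $B_1$. They are disjoint because the points $u(x_i)$ are distinct.
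\end{proof}

\begin{prop}\label{prop:double}
Let $f:X\to B$ be a smooth projective family of curves of genus $h$ over a projective variety, and let $D$ be the sum of $2k>0$ disjoint sections. After a finite surjective base change to another projective variety, there is a line bundle $L$ with $L^{\otimes2}\simeq\cO(D)$. The associated double cover $Y\to X$ is a smooth family of connected curves of genus $2h-1+k$.
\end{prop}

\begin{proof}
Squaring is a finite \'etale surjection $\Pic^k_{X/B}\to\Pic^{2k}_{X/B}$. After a finite base change, the section defined by $\cO(D)$ therefore lifts. Since $f$ has a section, the lift is represented by a line bundle $L_0$, and $L_0^{\otimes2}\simeq\cO(D)\otimes f^*N$ for a line bundle $N$ on $B$. By the Bloch--Gieseker lemma \cite[Thm.\ 4.1.10]{laz}, $N$ becomes a square $N_0^{\otimes2}$ after a further finite surjective base change. Take $L=L_0\otimes f^*N_0^{-1}$. Each fiber of $Y$ is a double cover of a smooth curve branched at $2k$ distinct points, so the last assertion follows from Riemann--Hurwitz.
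\end{proof}

\section{The index formula}\label{sec:index}

For smooth fibers, the formula in this section is the degree-$2$ part of the families $G$-index formula \cite[Thm.\ 1.1]{tshishiku}. We also need it for nodal fibers, so we include the short derivation from Riemann--Roch.

Let $f:X\to B$ be a family of stable curves over a smooth projective curve, with smooth general fiber. Let $p_1,\dots,p_n$ be disjoint sections that avoid the nodes, where $n=0$ is allowed, and let $D$ be their sum. An isomorphism $L^{\otimes m}\simeq\cO(D)$ defines a $\Z/m\Z$-cover $\mu:Y\to X$. We have $\mu_*\cO_Y=\bigoplus_jL^{-j}$, so the Hodge bundle of $Y\to B$ splits into the eigenbundles
\[\cE_j=f_*\big(\omega_{X/B}\otimes L^j\big),\qquad0\le j\le m-1.\]

\begin{prop}[{\bf Index formula}]\label{prop:index}
If the fibers of $Y\to B$ are connected, then
\begin{equation}\label{eqn:index}
\deg\cE_j=\lambda(X)+\frac{j(m-j)}{2m^2}\sum_{i=1}^n\psi(p_i).
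\end{equation}
\end{prop}

\begin{proof}
The case $j=0$ is the definition of $\lambda(X)$, so let $0<j<m$. The singularities of $X$ are of type $A$, and passing to the minimal resolution changes neither side. We may thus assume that $X$ is a smooth surface. The fibers of $Y$ are connected and reduced, so $H^0(X_b,L^{-j})=0$ for every $b$. By duality $R^1f_*(\omega\otimes L^j)=0$, where $\omega=\omega_{X/B}$. Grothendieck--Riemann--Roch now gives
\[\deg\cE_j=\lambda(X)+\tfrac12\,(\omega+jL)\cdot jL.\]
Numerically $L=D/m$. The sections are disjoint, and adjunction gives $\omega\cdot p_i=-p_i^2=\psi(p_i)$. Substituting yields (\ref{eqn:index}).
\end{proof}

{\it Remark.} Multiplying (\ref{eqn:index}) by $e^{2\pi ijk/m}$ and summing over $j$ produces the terms $\csc^2(\pi k/m)$ that appear in \cite{tshishiku}. We will use two special cases. For a double cover,
\begin{equation}\label{eqn:double}\lambda(Y)=2\lambda(X)+\frac18\sum_i\psi(p_i).\end{equation}
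For an unbranched cyclic cover, every eigenbundle has degree $\lambda(X)$.

\section{Constructing complete families}\label{sec:construct}

Here we prove the existence half of Theorem \ref{thm:three}, and then Theorem \ref{thm:main}. There are four steps.
\begin{itemize}
\item Step 1: For $t\ge5$ we build a unimodular symplectic lattice $M$ of rank $6$ from a real quadratic field.
\item Step 2: We choose a cocompact arithmetic Fuchsian group acting on $M$. It gives a complete family of abelian threefolds with a fixed elliptic quotient.
\item Step 3: We show that no member is decomposable, so that the family consists of Jacobians of smooth curves.
\item Step 4: We take iterated double covers and apply the index formula.
\end{itemize}

\subsection{The lattice $M$.}
Fix $t\ge5$ and a root $\theta$ of $x^2-tx+t$. The discriminant $t^2-4t$ lies strictly between $(t-3)^2$ and $(t-2)^2$, so $K=\Q(\theta)$ is a real quadratic field. We regard $K$ as a subfield of $\R$ and write $a\mapsto a'$ for its nontrivial automorphism. The polynomial is positive at $x=1$ and has its minimum at $t/2>1$. Hence
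\begin{equation}\label{eqn:theta}\theta>1\qquad\text{and}\qquad\theta'>1.\end{equation}

Let $R=\Z[\theta]$, and let $R^\vee\subset K$ be its dual for the trace form. On $\Lambda=R\oplus R^\vee\subset K^2$ the alternating form $\Tr\det(x,y)$ is integral and unimodular. We use instead the form
\[\lan x,y\ran=\Tr\big(\theta\det(x,y)\big).\]
The dual of $\Lambda$ for this form is $\theta^{-1}\Lambda$. Now $R^\vee=(2\theta-t)^{-1}R$ is a free $R$-module and $R/\theta R\simeq\Z/t\Z$, so $\theta^{-1}\Lambda/\Lambda\simeq(\Z/t\Z)^2$. Thus the form has type $(1,t)$: there is a basis $e_1,f_1,e_2,f_2$ of $\Lambda$ with $\lan e_1,f_1\ran=1$ and $\lan e_2,f_2\ran=t$, the two pairs being orthogonal.

The next inequality is the reason for this choice of form.

\begin{prop}\label{prop:trace}
If $x,y\in\Lambda$ and $\delta=\det(x,y)$ satisfies $\delta>0$ and $\delta'>0$, then $\lan x,y\ran\ge2$.
\end{prop}

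\begin{proof}
The number $\Tr\delta$ is a positive integer. By (\ref{eqn:theta}), the integer $\lan x,y\ran=\theta\delta+\theta'\delta'$ is strictly larger than $\delta+\delta'=\Tr\delta$.
\end{proof}

Let $N=\Z^2\subset\Q^2$, with standard basis $a,b$ and with the form $t\det$. Let $V$ be the orthogonal sum $K^2\oplus\Q^2$, and define
\[M=\Lambda+N+\Z\,\frac{e_2+a}{t}+\Z\,\frac{f_2-b}{t}\ \subset V.\]
The two new generators pair integrally with $\Lambda\oplus N$, and their pairing with each other is $(t-t)/t^2=0$. So the form is integral on $M$. It has Pfaffian $t^2$ on $\Lambda\oplus N$, which has index $t^2$ in $M$. Hence $M$ is unimodular. It is immediate from the definition that
\begin{equation}\label{eqn:glue}M\cap K^2=\Lambda,\qquad M\cap\Q^2=N,\qquad\operatorname{pr}(M)=\tfrac1tN,\end{equation}
where $\operatorname{pr}:V\to\Q^2$ is the projection.

\subsection{The arithmetic group $\Gamma$.}
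A point $\tau$ of the upper half-plane $\Hy$ defines a complex structure $J$ on $\R^2$ through the isomorphism $(x_1,x_2)\mapsto x_1+\tau x_2\in\C$. This identifies $\Hy$ with the set of complex structures satisfying $\det(v,Jv)>0$ for $v\ne0$. The group $\GL_2^+(\R)$ acts on this set holomorphically, by conjugation.

Fix a \emph{transcendental} number $\tau_0\in\Hy$, and let $J_0$ be the corresponding complex structure. Fix also a prime $\ell$ that is inert in $K$. We will use twice that
\begin{equation}\label{eqn:inert}\text{the $\ell$-adic valuation of $\Nm(c)=cc'$ is even for every $c\in K^\times$.}\end{equation}
Set
\[w=\begin{pmatrix}0&1\\-\ell&0\end{pmatrix}\in\GL_2^+(\Q),\qquad\text{so that }w^2=-\ell.\]

The map $(x,v)\mapsto(x,x',v)$ identifies $V\otimes\R$ with $\R^2\oplus\R^2\oplus\R^2$. It carries our form to $\theta\det\oplus\,\theta'\det\oplus\,t\det$. For $J\in\Hy$, give $V\otimes\R$ the complex structure
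\[\big(J,\ wJw^{-1},\ J_0\big).\]
Since $\theta,\theta',t$ are positive, our form is a Riemann form. Thus $P_J=(V\otimes\R)/M$ is a principally polarized abelian threefold, which depends holomorphically on $J$.

Next consider
\[Q=\{\gamma\in M_2(K):\gamma'=w\gamma w^{-1}\}=\left\{\begin{pmatrix}y&z\\-\ell z'&y'\end{pmatrix}:y,z\in K\right\}.\]
This is a quaternion algebra over $\Q$ with $Q\otimes\R\simeq M_2(\R)$. Its norm is $\det\gamma=\Nm(y)+\ell\Nm(z)$, which is nonzero for $\gamma\ne0$ by (\ref{eqn:inert}). So $Q$ is a division algebra. An element $\gamma\in Q$ of determinant $1$ acts symplectically on $V$ by $\gamma\oplus1$. Define
\[\Gamma=\{\gamma\in Q:\ \det\gamma=1,\ (\gamma\oplus1)M=M,\ \gamma\oplus1\text{ is trivial on }M/3M\}.\]
This group is commensurable with the norm-one group of an order in $Q$. It is therefore a cocompact lattice in $\SL_2(\R)$ \cite[Thm.\ 5.4.1]{katok}. It is torsion-free by Minkowski's lemma, so $\Sigma=\Gamma\backslash\Hy$ is a smooth projective curve.

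An element $\gamma\in\Gamma$ acts on $V\otimes\R$ as $(\gamma,w\gamma w^{-1},1)$, so it induces an isomorphism $P_J\to P_{\gamma J\gamma^{-1}}$. The $P_J$ thus descend to a principally polarized family $P\to\Sigma$ with level-$3$ structure. This family is algebraic because $\Sigma$ is projective. Its moduli map is nonconstant, because $\Hy$ injects into the Siegel space and $\Sp(M)$ is countable. Finally, $\operatorname{pr}$ is $\Gamma$-invariant and complex linear. It induces a morphism
\begin{equation}\label{eqn:pi}\pi:P\to E:=(\R^2,J_0)/\tfrac1tN\end{equation}
that is a surjective homomorphism on each fiber.

\subsection{Avoiding products.}

\begin{prop}\label{prop:indec}
For every $J\in\Hy$, the threefold $P_J$ is indecomposable.
\end{prop}

\begin{proof}
A decomposable threefold has a factor of dimension $1$. So suppose that there are vectors $m_1=(x_1,v_1)$ and $m_2=(x_2,v_2)$ in $M$, with $\lan m_1,m_2\ran=1$, that form a positively oriented real basis of a complex line $\Pi\subset V\otimes\R$. Let $A\in M_2(K)$ be the matrix with columns $x_1,x_2$, and let $A_0\in M_2(\Q)$ be the matrix with columns $v_1,v_2$. In the basis $m_1,m_2$, the three projections $\Pi\to\R^2$ have matrices $A$, $A'$ and $A_0$. These projections are complex linear, so each matrix is either zero or has positive determinant.

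\smallskip
{\it Case 1:} $A_0=0$. Then $m_1,m_2\in\Lambda$ by (\ref{eqn:glue}), and both $\det A$ and $\det A'$ are positive. Proposition \ref{prop:trace} gives $\lan m_1,m_2\ran\ge2$, a contradiction.

\smallskip
{\it Case 2:} $A=0$. Then $m_1,m_2\in N$ by (\ref{eqn:glue}), so $t$ divides $\lan m_1,m_2\ran$. This is again a contradiction.

\smallskip
{\it Case 3:} $A$ and $A_0$ are invertible. Let $I$ be the matrix of the complex structure of $\Pi$. Then
\[J=AIA^{-1},\qquad wJw^{-1}=A'IA'^{-1},\qquad J_0=A_0IA_0^{-1}.\]
By the first two equations, the matrix $F=A'^{-1}wA\in\GL_2(K)$ commutes with $I$.

Suppose that $F$ is not scalar. The two eigenlines of $I$ in $\C^2$ are then the eigenlines of $F$, so they are defined over $\overline\Q$. By the third equation the same holds for the eigenlines of $J_0$. One of these is spanned by $(-\tau_0,1)$, which contradicts the transcendence of $\tau_0$.

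Hence $F$ is a scalar $c\in K^\times$, that is, $wA=cA'$. Conjugating gives $wA'=c'A$. Therefore $-\ell A=w^2A=cc'A$, which contradicts (\ref{eqn:inert}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three} for $t\ge5$]
Apply Proposition \ref{prop:torelli} to $P\to\Sigma$. We obtain a family $X\to B$ with a section, over a smooth projective curve. By Proposition \ref{prop:indec} all its fibers are smooth curves of genus $3$. The moduli map $B\to\cM_3$ is nonconstant, hence finite.

Let $u:X\to E$ be the Abel--Jacobi map defined by the section, followed by (\ref{eqn:pi}). On first homology, $X_b\to E$ induces the surjection $\operatorname{pr}:M\to\frac1tN$. The two coordinates of this map in the basis $a/t,\,b/t$ are $\lan\,\cdot\,,b\ran$ and $-\lan\,\cdot\,,a\ran$. So a basis of $H^1(E;\Z)$ pulls back to the Poincar\'e duals of $\pm a$ and $\pm b$. The degree of $X_b\to E$ is the absolute value of their cup product, which is $\lan a,b\ran=t$.
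\end{proof}

{\bf Example.} For $t=5$ one can take $K=\Q(\sqrt5)$, $\theta=(5+\sqrt5)/2$, $\ell=2$, and $\tau_0=\sqrt{-1}\,\log2$. The algebra $Q$ is then $(5,-2)_\Q$.

\subsection{Applying the index formula.}

\begin{prop}\label{prop:step}
Suppose that there is a complete $(h,E)$-family of dimension $d\ge0$. Then for every $g\ge2h$ there is a complete $(g,E)$-family of dimension $d+1$.
\end{prop}

\begin{proof}
Let $X\to B$ be the given family, and put $k=g-2h+1\ge1$. Apply Proposition \ref{prop:sections} with $n=2k$, and then Proposition \ref{prop:double}. We obtain a projective variety $B'$ with a finite surjective map $p_1:B'\to X$, and a double cover $Y\to X\times_BB'$ branched along disjoint sections $p_1,\dots,p_{2k}$. The base $B'$ has dimension $d+1$, and $Y\to B'$ is smooth of genus $g$. The composition $Y\to X\to E$ is nonconstant on each fiber.

It remains to show that $B'\to\cM_g$ is finite. Since $B'$ is projective, it suffices to show that no curve is contracted. Let $C$ be the normalization of an irreducible curve in $B'$, and let $X_C$ and $Y_C$ be the induced families. By (\ref{eqn:double}),
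\[\lambda(Y_C)=2\lambda(X_C)+\frac18\sum_{i=1}^{2k}\psi(p_i).\]
Every term on the right is nonnegative by (P1) and (P2). We show that one of them is positive.

If $C\to B$ is nonconstant, then so is $C\to\cM_h$, and $\lambda(X_C)>0$ by (P1). Otherwise $C$ maps to a point $b\in B$, and $X_C=X_b\times C$. In this case $p_1:C\to X_b$ is nonconstant, because $B'\to X$ is finite. Hence $\psi(p_1)=(2h-2)\deg p_1>0$.

In both cases $\lambda(Y_C)>0$. By (P1), the map $C\to\cM_g$ is nonconstant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:six}]
We use induction on $d$. Let $d=1$. For $g=3$ we have the family just constructed. For $g\ge4$, apply Proposition \ref{prop:step} to a single bielliptic curve of genus $2$, viewed as a complete family of dimension $0$. For $d\ge2$, apply Proposition \ref{prop:step} with $h=3\cdot2^{d-2}$. The image of the base is a complete subvariety of $\cM_g$ of dimension $d$. The corollary is the case $d=2$.
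\end{proof}

\section{Further applications}\label{sec:app}

\subsection{Pointed curves.}

\begin{proof}[Proof of Corollary \ref{cor:pointed}]
Take a complete $(g,E)$-family $X\to B$ of dimension $d$, and apply Proposition \ref{prop:sections}. The sections define a map $B_1\to\cM_{g,n}$. Its composition with $\cM_{g,n}\to\cM_{g,1}$ factors as $B_1\to X\to\cM_{g,1}$, and both of these maps are finite. So the image of $B_1$ is a complete subvariety of dimension $d+1$.

Conversely, let $C$ be a smooth curve and let $Z$ be a complete variety of $n$-tuples of distinct points of $C$. The fiber over $p$ of the first projection $Z\to C$ is complete and lies in the affine variety $(C\setminus\{p\})^{n-1}$, so it is finite. Hence $\dim Z\le1$. It follows that every complete subvariety of $\cM_{g,n}$ has dimension at most $r(g)+1$. For $g=3$ this bound equals $2$, by Diaz's theorem.
\end{proof}

\subsection{Covers of small degree.}
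We now finish the proof of Theorem \ref{thm:three}. A curve of genus $3$ has no map of degree $1$ to $E$. So suppose that $X\to B$ is a complete $(3,E)$-family of dimension $1$ that is primitive of degree $t\in\{2,3,4\}$. We may assume that $B$ is smooth, and we will pass to finite covers of $B$ without changing the notation. Put $\lambda=\lambda(X)$, which is positive by (P1).

\smallskip
{\bf A family of genus-$2$ curves.} Let $\Lambda_b$ be the kernel of $H_1(X_b;\Z)\to H_1(E;\Z)$. Its orthogonal complement is Poincar\'e dual to $u^*H^1(E;\Z)$. This is a primitive sublattice of rank $2$, on which the intersection form is $t$ times a unimodular form. As $H_1(X_b;\Z)$ is unimodular, it follows that $\Lambda_b^\vee/\Lambda_b\simeq(\Z/t\Z)^2$.

After a base change, the monodromy acts trivially on this finite group. Choose a cyclic subgroup of order $t$. Its preimage in $\Lambda_b^\vee$ is a unimodular lattice, and these lattices define a family of principally polarized abelian surfaces. By Proposition \ref{prop:torelli}, we may assume that they are the Jacobians of a family $S\to B$ of stable genus-$2$ curves of compact type, with a section. By construction there is a monodromy-invariant surjection
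\[\alpha:H_1(S_b;\Z)\to\Z/t\Z\qquad\text{with kernel }\Lambda_b.\]
Since $\Jac(X/B)$ is isogenous to $\Jac(S/B)\times E$, we have $\lambda(S)=\lambda$.

The general fiber of $S$ is smooth. Otherwise every fiber would be a union of two elliptic curves, whose $j$-invariants would be constant on the complete curve $B$, and we would have $\lambda=0$.

A singular fiber is a union $F_1\cup F_2$ of two elliptic curves meeting at one node. Near the node, $S$ has an equation $xy=s^{m_b}$, where $s$ is a coordinate on $B$. We call $m_b$ the \emph{thickness} of the node. Mumford's relation $10\lambda=\delta_0+2\delta_1$ on $\overline{\cM}_2$ \cite{mumford} gives
\begin{equation}\label{eqn:mumford}\sum_bm_b=5\lambda.\end{equation}
Moreover,
\begin{equation}\label{eqn:nonzero}\alpha\text{ is nonzero on both }H_1(F_1;\Z)\text{ and }H_1(F_2;\Z).\end{equation}
Indeed, if it vanished on $H_1(F_i;\Z)$, this would be a unimodular sublattice of $\Lambda_b\subset H_1(X_b;\Z)$ spanning a complex line. Then $\Jac(X_b)$ would be decomposable.

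\smallskip
{\bf An elliptic quotient.} Let $m\in\{2,3,4\}$ divide $t$. Since $S\to B$ has a section, the Leray spectral sequence shows that $\alpha\bmod m$ extends to a class in $H^1(S;\Z/m\Z)$. This class defines an unbranched cyclic cover $\widetilde S\to S$ with connected fibers. For $0<j<m$ the eigenbundle $\cE_j$ is a line bundle, and the index formula (\ref{eqn:index}) gives $\deg\cE_j=\lambda$.

The hyperelliptic involution of $S$ sends $\alpha$ to $-\alpha$, so after a base change it lifts to $\widetilde S$. Each lift $\iota$ is an involution that inverts the deck group. It acts as $-1$ on $\cE_0$ and exchanges $\cE_j$ with $\cE_{m-j}$. If $m$ is even, composing $\iota$ with a generator of the deck group changes its sign on $\cE_{m/2}$. We choose $\iota$ so that
\[\iota=+1\text{ on }\cE_1\text{ if }m=2,\qquad\iota=-1\text{ on }\cE_2\text{ if }m=4.\]
In all three cases, the invariant part of the Hodge bundle of $\widetilde S$ is isomorphic to $\cE_1$. So $W=\widetilde S/\iota$ is a family of nodal curves of genus $1$, and its Hodge bundle has degree $\lambda$. Let $n_b$ be the order of the pole of its $j$-invariant at $b$. Then
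\begin{equation}\label{eqn:j}\sum_bn_b=12\lambda.\end{equation}
Recall that $n_b$ is the total thickness of the nodes on the cycle of the dual graph of $W_b$, and that $n_b=0$ if this graph is a tree. If $S_b$ is smooth, then so is $W_b$.

\begin{prop}\label{prop:poles}
Let $S_b=F_1\cup F_2$ be a singular fiber, and let $G_i\subset\Z/m\Z$ be the image of $H_1(F_i;\Z)$. Then $n_b$ is given by the following table.
\[\begin{array}{c|ccccc}
m&2&2&3&4&4\\
(|G_1|,|G_2|)&(2,2)&(2,1)&(3,3)&(4,4)&(4,2)\\\hline
n_b&4m_b&0&3m_b&2m_b&4m_b
\end{array}\]
\end{prop}

\begin{proof}
The fiber $\widetilde S_b$ has $m$ nodes, each of thickness $m_b$. Label them by $\Z/m\Z$, compatibly with the deck group. The components over $F_i$ are elliptic curves, indexed by the cosets of $G_i$. The involution $\iota$ preserves the preimages of $F_1$ and $F_2$, and it acts on the nodes by $z\mapsto c-z$ for some $c$. Two nodes exchanged by $\iota$ give one node of $W_b$, of thickness $m_b$. At a fixed node $\iota$ acts by $(x,y)\mapsto(-x,-y)$, so the image is a node of thickness $2m_b$.

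Suppose first that $G_1=G_2=\Z/m\Z$. Then $W_b$ has two components. If $m=3$, one node is fixed and two are exchanged, so $n_b=3m_b$. Now let $m$ be even. The deck group acts on both components of $\widetilde S_b$ by translations, so it fixes their holomorphic forms. A generator of the fiber of $\cE_{m/2}$ must therefore have poles, and its residue at the node $z$ is a nonzero constant times $(-1)^z$. Hence $\iota$ acts on $\cE_{m/2}$ by $(-1)^c$. If $m=2$, then $c$ is even by our choice of $\iota$. Both nodes are fixed, and $n_b=4m_b$. If $m=4$, then $c$ is odd. The nodes are exchanged in two pairs, and $n_b=2m_b$.

If $m=2$ and $G_2$ is trivial, the dual graph of $\widetilde S_b$ is a tree, so $n_b=0$.

Finally let $m=4$ and $|G_2|=2$. There are two components over $F_2$. The fiber of $\cE_2$ is spanned by the form that equals the pullback of a nonzero holomorphic form of $F_2$ on one of them, its negative on the other, and zero over $F_1$. The involution $\iota$ covers the elliptic involution of $F_2$. So it acts on this form by $-1$ if it preserves the two components, and by $+1$ if it exchanges them. By our choice it preserves them, which means that $c$ is even. The two solutions of $2z=c$ are then fixed nodes, and they lie on the same component over $F_2$. Their images form the cycle of $W_b$, so $n_b=4m_b$.
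\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three} for $t\le4$]
By (\ref{eqn:nonzero}) and the surjectivity of $\alpha$, every singular fiber appears in the table, up to exchanging $F_1$ and $F_2$. We combine the table with (\ref{eqn:j}).

If $t=2$, then $\sum m_b=3\lambda$. If $t=3$, then $\sum m_b=4\lambda$. If $t=4$, write $\sum m_b=\nu_1+\nu_2$, where $\nu_1$ comes from the fibers on which $\alpha$ has order $4$ on both components. Taking $m=2$ gives $4\nu_1=12\lambda$, and taking $m=4$ gives $2\nu_1+4\nu_2=12\lambda$. Hence $\sum m_b=\frac92\lambda$. Since $\lambda>0$, each of these three values contradicts (\ref{eqn:mumford}).
\end{proof}

{\it Remark.} The three values fall short of $5\lambda$ by $2\lambda$, $\lambda$ and $\frac12\lambda$. The numbers $2$, $1$, $\frac12$ are the weights of the paramodular forms in \cite{gn} that vanish exactly on the locus of products for $t=2,3,4$. For $t\ge5$ no such form can exist, since the abelian surfaces $\ker(P_J\to E)$ form a complete nonconstant family that avoids this locus.

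\end{document}
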